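\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\g}{\widetilde{g}}
\newcommand{\cub}[2]{\Big(\frac{#1}{#2}\Big)_3}
\newcommand{\md}[1]{\ (\mathrm{mod}\ #1)}

\begin{document}
\title{Bounded gaps between primes in Kummer's classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that each of Kummer's three classes of primes contains infinitely many pairs at bounded distance. More generally, the primes whose cubic Gauss sum has its angle in a given interval satisfy the Maynard--Tao theorem, and have level of distribution $1/5$.

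Both results come from the bound $X^{5/6+\eps}q^{-1/6}$ for smoothed sums of cubic Gauss sums over the primes in a single progression modulo $q$. The main input is a large sieve inequality for cubic symbols whose two arguments have norms in prescribed residue classes. It takes us past the exponent $1/6$ at which Heath-Brown's cubic large sieve stops.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background and statement of results}

For a prime $p\equiv1\md3$ write
\[
\sum_{x\md p}e^{2\pi i x^3/p}=2\sqrt p\,\cos\theta_p,\qquad 0<\theta_p<\pi .
\]
In 1846 Kummer sorted these primes into three classes, according as $\theta_p$ lies in
\[
I_1=[0,\pi/3],\qquad I_2=[\pi/3,2\pi/3]\qquad\text{or}\qquad I_3=[2\pi/3,\pi].
\]
The number $\cos3\theta_p$ can be read off from the factorisation of $p$ in the Eisenstein integers. The class of $p$ is the further information needed to recover $\theta_p$.

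Heath-Brown and Patterson \cite{HBP} proved that $\theta_p$ is equidistributed, and Heath-Brown \cite{HB} later showed that
\begin{equation}\label{hbbound}
\sum_{\substack{p\le X\\p\equiv1\md3}}\cos\theta_p\ll_\eps X^{5/6+\eps}.
\end{equation}
Patterson conjectured that this sum is asymptotic to a constant times $X^{5/6}/\log X$. Dunn and Radziwi\l\l\ \cite{DR} proved a smoothed form of the conjecture under the Generalised Riemann Hypothesis, and an unconditional proof has been announced in \cite{OAI}.

The theorems of Zhang \cite{Zh} and of Maynard \cite{May} and Tao on bounded gaps have been extended to many sets of primes defined by an equidistribution law. Thorner treated Chebotarev sets \cite{Th1} and sets cut out by Hecke characters \cite{Th2}. Sato--Tate conditions were studied in \cite{GKPPS}, and Maynard gave a general framework in \cite{May2}. The Bombieri--Vinogradov theorems behind these examples come from $L$-functions with Euler products. Gauss sums are not multiplicative, so Kummer's classes fall outside their scope. Hecke characters control $\cos 3\theta_p$, but say nothing about the class of $p$. As far as we know, it has remained open whether a given Kummer class has bounded gaps.

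We settle this for every interval of angles. Let $I\subset[0,\pi]$ be an interval of length $\pi\delta>0$, and put
\[
\mathcal P_I:=\{p\equiv1\md3:\theta_p\in I\}.
\]

\begin{theorem}\label{gaps}
Let $p_1<p_2<\cdots$ be the elements of $\mathcal P_I$. For every integer $m\ge1$,
\[
\liminf_{n\to\infty}\,(p_{n+m}-p_n)\ll (m/\delta)^3\exp(10m/\delta),
\]
with an absolute implied constant.
\end{theorem}

For each Kummer class the bound is $O(m^3e^{30m})$. Theorem \ref{gaps} follows from a Bombieri--Vinogradov theorem. Let $\pi_I(X;q,a)$ count the $p\in\mathcal P_I$ with $p\le X$ and $p\equiv a\md q$.

\begin{theorem}\label{bv}
For $0<\sigma<1/5$ and $A>0$ we have
\[
\sum_{\substack{q\le X^\sigma\\3\nmid q}}\max_{(a,q)=1}
\Big|\pi_I(X;q,a)-\frac{\delta\,\pi(X)}{2\varphi(q)}\Big|\ll_{\sigma,A}\frac X{(\log X)^A}.
\]
\end{theorem}

The part of Theorem \ref{bv} that involves Gauss sums needs no average over $q$. Let $K\ge1$, and let $W$ be a smooth function satisfying
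\begin{equation}\label{Wcond}
\operatorname{supp}W\subset[1/2,4],\qquad W^{(j)}\ll_jK^j\quad(j\ge0).
\end{equation}

\begin{theorem}\label{uniform}
Let $X\ge10$, $q\le X$ and $(3a,q)=1$. Let $k$ be an integer with $3\nmid k$ and $|k|\le K$. Then
\[
\sum_{\substack{p\equiv1\md3\\p\equiv a\md q}}\cos(k\theta_p)\,(\log p)\,W\Big(\frac pX\Big)
\ll_\eps K^3X^{5/6+\eps}q^{-1/6}.
\]
\end{theorem}

For $q=1$ this has the exponent of \eqref{hbbound}. It saves a power over the trivial bound $X/q$ whenever $q\le X^{1/5-\eta}$ with $\eta>0$. The closest earlier result we know with an explicit dependence on the modulus is due to Dunn \cite[Theorem 1.1]{Dun}. It concerns the coefficients of a cubic metaplectic cusp form, and gives $X^{33/34+\eps}\Nm(v)^{4+\eps}$ for an Eisenstein modulus $v$.

\begin{corollary}\label{classes}
Let $\eta>0$, $q\le X^{1/5-\eta}$ and $(3a,q)=1$. Let $P$ be the number of primes in $(X,2X]$ that are congruent to $1$ modulo $3$ and to $a$ modulo $q$. Then each Kummer class contains
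\[
\tfrac13P+O_\eta\big(X^{1-\eta/6}/q\big)
\]
of these primes.
\end{corollary}

Theorem \ref{uniform} rests on a linear and a bilinear estimate. Let $\omega=e^{2\pi i/3}$, $\OO=\mathbb Z[\omega]$ and $\Nm(z)=|z|^2$. Call $c\in\OO$ \emph{primary} if $c\equiv1\md3$. Let $(\frac{\cdot}{c})_3$ be the cubic residue symbol and $\g(c)$ the normalised cubic Gauss sum (see \S\ref{gausssec}). Let $V:\mathbb C\to\mathbb C$ be smooth and supported in $1/2\le|z|^2\le4$, with all partial derivatives of order $j\ge0$ bounded by $O_j(K^j)$.

\begin{prop}\label{typeI}
Let $X\ge10$ and $(3a,q)=1$, and let $d$ be primary. Then
\[
\sum_{\substack{c\text{ primary},\ d\mid c\\\Nm(c)\equiv a\md q}}\g(c)\,V\Big(\frac c{\sqrt X}\Big)
\ll_\eps K^3(Xq)^\eps\Big(X^{1/2}q^{1/2}+\frac{X^{5/6}}{q^{1/2}\Nm(d)}\Big).
\]
\end{prop}

Given $q$, we call a sequence $\boldsymbol\beta=(\beta_n)$ \emph{$N$-admissible} if it is supported on squarefree primary $n$ with $N/2<\Nm(n)\le N$, and these norms all lie in one reduced residue class modulo $q$.

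\begin{theorem}\label{sieve}
Let $1\le N\le M$ and $(3b,q)=1$. For every $N$-admissible $\boldsymbol\beta$,
\[
\sum_{\substack{m\in\OO,\ \Nm(m)\le M\\\Nm(m)\equiv b\md q}}\Big|\sum_n\beta_n\cub mn\Big|^2
\ll_\eps(Mq)^\eps\Big(\frac Mq+q^{1/2}N+\frac{(MN)^{2/3}}{q^{1/3}}\Big)\|\boldsymbol\beta\|_2^2.
\]
\end{theorem}

\subsection{Outline of the method}

\subsubsection{Linear sums}
Gauss sums are essentially the Fourier coefficients of the cubic theta function. We detect the conditions on $c$ with additive characters, and bound the resulting sums by values of the theta function near the boundary. This device goes back to Wilton \cite{Wil}, and is used for metaplectic cusp forms in \cite{Dun}. The theta function is not cuspidal. Bounding its constant terms in absolute value would give $\Nm(d)^{-2/3}$ in Proposition \ref{typeI} where we need $\Nm(d)^{-1}$. We show that the unwanted constant terms cancel.

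\subsubsection{Bilinear sums}
Heath-Brown's cubic large sieve has the constant $M+N+(MN)^{2/3}$. Its last term cannot be removed \cite{DR,FDH}. That term contributes $X^{5/6}$ to the sum over primes, and so limits the modulus to $q<X^{1/6}$.

As in \cite{HB} and \cite{DR}, we expand the square and apply Poisson summation in $m$. The congruence on $\Nm(m)$ produces a Kloosterman sum modulo $q$. Because $\Nm(n)$ is fixed modulo $q$, this sum does not depend on $n$, and we can apply Weil's bound without losing the cancellation in $n$. We then apply Poisson summation again, now with no congruence condition. The two steps replace an outer sum of length $M$ by one of length $M/q^2$, at the cost of a factor $q^{1/2}$. In the shorter sum the large terms come from integers that are nearly cubes. For those we use the fact that $\boldsymbol\beta$ has sparse support.

\subsection{Conventions}
The letter $p$ denotes a rational prime, and $q$ a positive integer coprime to $3$. Divisors of a primary element are taken to be primary. We write $\mu$ and $\Lambda$ for the M\"obius and von Mangoldt functions of $\OO$. The number $\eps>0$ is arbitrarily small and may change from line to line, and we use the divisor bound without comment.

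\section{Preliminaries}

\subsection{Cubic symbols and Gauss sums}\label{gausssec}
The following facts can be found in \cite[\S\S1--2]{DR}. Put $\lambda=\sqrt{-3}$, $e(x)=e^{2\pi ix}$ and $\check e(z)=e(z+\bar z)$. The lattice dual to $\OO$ under $\check e$ is $\lambda^{-1}\OO$.

For primary $m,n$ we have the reciprocity law $(\frac mn)_3=(\frac nm)_3$, and $(\frac{-1}n)_3=1$. If $n\equiv1\md9$, then $(\frac\omega n)_3=(\frac\lambda n)_3=1$. For squarefree $n$ the character $(\frac\cdot n)_3$ is primitive modulo $n$. For primary $c$ let
\[
\g(c):=\frac1{|c|}\sum_{x\md c}\cub xc\check e\Big(\frac xc\Big).
\]
Then $|\g(c)|=\mu^2(c)$ and $\g(\bar c)=\overline{\g(c)}$. Moreover
\begin{equation}\label{gaussfacts}
\g(mn)=\g(m)\g(n)\overline{\cub mn},\qquad \g(c)^3=\mu(c)\frac c{|c|}.
\end{equation}
If $p=\varpi\bar\varpi$ with $\varpi$ primary, then $\{\g(\varpi),\g(\bar\varpi)\}=\{e^{i\theta_p},e^{-i\theta_p}\}$. Hence, for $\ell\in\mathbb Z$ and $\nu\in\{0,1\}$,
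\begin{equation}\label{cosine}
2\cos\big((3\ell+\nu)\theta_p\big)=(-1)^\ell\sum_{\substack{\varpi\text{ primary}\\\Nm(\varpi)=p}}\g(\varpi)^\nu\Big(\frac\varpi{|\varpi|}\Big)^\ell.
\end{equation}

\subsection{An exponential sum on a conic}
For a positive integer $r$, an integer $b$ and $h\in\OO$, let
\[
\mathcal K(h,b;r):=\sum_{\substack{x\in\OO/r\OO\\\Nm(x)\equiv b\md r}}\check e\Big(\frac{hx}{\lambda r}\Big).
\]

\begin{lemma}\label{conic}
If $(3b,r)=1$, then
\[
\mathcal K(h,b;r)\ll r^{1/2+\eps}\sum_{j\mid r,\ j\mid h}j^{1/2},
\]
where $j$ runs over positive rational integers. In particular, $\Nm(x)\equiv b\md r$ has $O(r^{1+\eps})$ solutions in $\OO/r\OO$.
\end{lemma}

\begin{proof}
Detecting the congruence with additive characters gives
\[
\mathcal K(h,b;r)=\frac1r\sum_{jr_1=r}\ \sum_{\substack{u\md{r_1}\\(u,r_1)=1}}e\Big(\frac{-ub}{r_1}\Big)
\sum_{x\in\OO/r\OO}e\Big(\frac{u\Nm(x)}{r_1}\Big)\check e\Big(\frac{hx}{\lambda r}\Big).
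\]
The inner sum vanishes unless $j\mid h$. In that case choose $y\in\OO$ with $\lambda y\equiv h/j\md{r_1}$. Completing the square shows that the inner sum equals
\[
j^2\,e\Big(\frac{-u^{-1}\Nm(y)}{r_1}\Big)G,\qquad G:=\sum_{x\in\OO/r_1\OO}e\Big(\frac{u\Nm(x)}{r_1}\Big).
\]
Since $3\nmid r_1$, every unit modulo $r_1$ is a norm, so $G$ does not depend on $u$. The trace form is nondegenerate modulo $r_1$, so $|G|=r_1$. The sum over $u$ is now a Kloosterman sum with one argument coprime to $r_1$. It is $O(r_1^{1/2+\eps})$ by Weil's bound \cite[Corollary 11.12]{IK}. Thus $j$ contributes $O(r^{-1}j^2r_1^{3/2+\eps})=O(j^{1/2}r^{1/2+\eps})$.
\end{proof}

\subsection{The cubic theta function}\label{thetasec}
The group $\operatorname{SL}_2(\OO)$ acts on $\mathbb H^3=\{(z,v):z\in\mathbb C,\ v>0\}$. Let $\Gamma_1(3)$ be the subgroup of matrices congruent to the identity modulo $3$. Kubota's character on $\Gamma_1(3)$ is given by
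\[
\chi\begin{pmatrix}\alpha&*\\\beta&*\end{pmatrix}=\cub\beta\alpha\quad\text{if }\beta\ne0,
\]
and it equals $1$ if $\beta=0$. We need three properties of the cubic theta function $\vartheta$, all due to Kubota and Patterson \cite{Pat} (see also \cite{DR}).

\begin{enumerate}
\item[(T1)] $\vartheta(\gamma w)=\chi(\gamma)\vartheta(w)$ for $\gamma\in\Gamma_1(3)$ and $w\in\mathbb H^3$.
\item[(T2)] With a suitable normalisation there is an absolutely convergent expansion
\[
\vartheta(z,v)=C_0v^{2/3}+\sum_{0\ne m\in\OO}\tau(m)\,vK_{1/3}(4\pi|\lambda^{-3}m|v)\,\check e(\lambda^{-3}mz).
\]
If $m=cf^3$ with $c,f$ primary and $c$ squarefree, then $\tau(m)=\overline{\g(c)}\,|f|$. For all other primary $m$ we have $\tau(m)=0$.
\item[(T3)] For $\sigma\in\operatorname{SL}_2(\OO)$ and $v\ge1/2$ we have $\vartheta(\sigma(z,v))=C_\sigma v^{2/3}+O(1)$, where $C_\sigma\ll1$ and the implied constants are absolute.
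\end{enumerate}
Property (T3) follows from the Fourier expansions at the finitely many cusps of $\Gamma_1(3)$. The stabiliser of $\infty$ preserves $v$, so $C_\sigma$ depends only on the cusp $x=\sigma\infty$. We denote it by $C(x)$. By (T1),
\begin{equation}\label{cusptransform}
C(\gamma x)=\chi(\gamma)C(x)\qquad(\gamma\in\Gamma_1(3)).
\end{equation}

Let $h_x(w)$ be the $v$-coordinate of $\sigma^{-1}w$. Then $h_\infty(z,v)=v$, and for $x=s/t$ in lowest terms
\begin{equation}\label{height}
h_x(z,v)=\frac v{\Nm(t)(|z-x|^2+v^2)}.
\end{equation}
For every $w$ the maximum of $h_x(w)$ over all cusps is attained, and it is at least $1/2$.

\section{Large sieve inequalities and Vaughan's identity}

We use the following two inequalities.

\begin{theorem}[{Heath-Brown \cite[Theorem 2]{HB}}]\label{hbsieve}
Let $M,N\ge1$, and let $\boldsymbol\beta$ be supported on squarefree primary $n$ with $\Nm(n)\le N$. Then
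\[
\sum_{\substack{m\text{ primary}\\\Nm(m)\le M}}\mu^2(m)\Big|\sum_n\beta_n\cub mn\Big|^2
\ll(MN)^\eps\big(M+N+(MN)^{2/3}\big)\|\boldsymbol\beta\|_2^2.
\]
\end{theorem}

\begin{theorem}[Huxley \cite{Hux}]\label{huxley}
Let $Q,N\ge1$, and let $\boldsymbol\beta$ be supported on $n\in\OO$ with $\Nm(n)\le N$. Then
\[
\sum_{\Nm(\mathfrak m)\le Q}\ \sum_\psi\Big|\sum_n\beta_n\psi(n)\Big|^2\ll(Q^2+N)\|\boldsymbol\beta\|_2^2,
\]
where $\mathfrak m$ runs over nonzero ideals and $\psi$ over the primitive characters of $(\OO/\mathfrak m)^\times$.
\end{theorem}

Vaughan's identity \cite[Proposition 13.4]{IK} holds in $\OO$ with the usual proof. For $D\ge1$ and primary $c$ with $\Nm(c)>D$, it reads
\begin{equation}\label{vaughan}
\Lambda(c)=\sum_{\substack{d\mid c\\\Nm(d)\le D}}\mu(d)\log\Nm\Big(\frac cd\Big)
-\sum_{\substack{d_1d_2\mid c\\\Nm(d_1),\Nm(d_2)\le D}}\mu(d_1)\Lambda(d_2)
+\sum_{\substack{d_1d_2\mid c\\\Nm(d_1),\Nm(d_2)>D}}\mu(d_1)\Lambda(d_2).
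\end{equation}

\section{Proofs of Theorems \ref{gaps}--\ref{uniform} and Corollary \ref{classes}}

Here we take Proposition \ref{typeI} and Theorem \ref{sieve} for granted. They are proved in \S\ref{typeIsec} and \S\ref{typeIIsec}.

\subsection{A single progression}

\begin{proof}[Proof of Theorem \ref{uniform}]
If $X^{1/5}<q\le X$, the trivial bound $X^{1+\eps}/q$ suffices. Suppose that $q\le X^{1/5}$. After changing the sign of $k$ if necessary, we have $k=3\ell+1$ with $|\ell|\le K$. The inert primes of $\OO$ contribute $O(X^{1/2+\eps})$ to the sum below. By \eqref{cosine} it is therefore enough to bound
\[
\sum_{\substack{c\text{ primary}\\\Nm(c)\equiv a\md q}}\Lambda(c)\,\g(c)\Big(\frac c{|c|}\Big)^\ell W\Big(\frac{\Nm(c)}X\Big).
\]
We insert \eqref{vaughan} with
\[
D=X^{1/3}q^{-2/3}.
\]

Consider the first sum in \eqref{vaughan}, together with the terms of the second sum that have $\Nm(d_1d_2)\le D$. Apply Proposition \ref{typeI} with $V(z)=W(|z|^2)(z/|z|)^\ell$, and with this function times $\log|z|^2$. These terms contribute
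\[
\ll K^3X^\eps\big(DX^{1/2}q^{1/2}+X^{5/6}q^{-1/2}\big)\ll K^3X^{5/6+\eps}q^{-1/6}.
\]

In the remaining terms write $c=mn$, with $m=d_1d_2$ in the second sum and $m=d_1$ in the third. Since $D^3\le X$, both $m$ and $n$ have norm at least $D/2$. We split them into dyadic ranges and separate the variables in $W$ by Mellin inversion, which costs a factor $O(K)$. This leaves $O(X^\eps)$ sums
\[
\mathscr B=\sum_{\substack{M/2<\Nm(m)\le M,\ N/2<\Nm(n)\le N\\\Nm(m)\Nm(n)\equiv a\md q}}\alpha_m\beta_n\,\g(mn)
\]
over primary $m,n$, with $\alpha_m,\beta_n\ll X^\eps$ and $MN\asymp X$. By symmetry we may assume that $D\ll N\le M$.

Use \eqref{gaussfacts}, and split $\mathscr B$ according to the reduced class $b$ of $\Nm(m)$ modulo $q$. This fixes the class of $\Nm(n)$, and the restriction of $\overline{\beta_n\g(n)}$ to that class is $N$-admissible. Apply the Cauchy--Schwarz inequality in $m$, then Theorem \ref{sieve}, and then the Cauchy--Schwarz inequality in $b$. We obtain
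\begin{align*}
\mathscr B&\ll X^\eps\Big(\frac Mq+q^{1/2}N+\frac{X^{2/3}}{q^{1/3}}\Big)^{1/2}\|\boldsymbol\alpha\|_2\|\boldsymbol\beta\|_2\\
&\ll X^\eps\big(X(Dq)^{-1/2}+X^{3/4}q^{1/4}+X^{5/6}q^{-1/6}\big).
\end{align*}
The first term equals the third. The second is at most the third because $q\le X^{1/5}$.
\end{proof}

Next we remove the smooth weight. Put
\[
\mathscr C_k(X;q,a):=\sum_{\substack{X<p\le2X\\p\equiv1\md3,\ p\equiv a\md q}}\cos(k\theta_p).
\]
Choose a smooth function $0\le U\le1$ that equals $1$ on $[1,2]$, is supported in $[1-1/(2K),2+1/K]$, and satisfies $U^{(j)}\ll_jK^j$. Then $W(x)=U(x)/\log(xX)$ satisfies \eqref{Wcond}, and
\begin{equation}\label{unsmooth}
\mathscr C_k(X;q,a)=\sum_{\substack{p\equiv1\md3\\p\equiv a\md q}}\cos(k\theta_p)(\log p)W\Big(\frac pX\Big)+O\Big(\frac X{Kq}+1\Big).
\end{equation}
Suppose that $q\le X^{1/5-\eta}$, so that $X^{5/6}q^{-1/6}\le X^{1-5\eta/6}/q$. Theorem \ref{uniform} with $K=X^{\eta/5}$ gives
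\begin{equation}\label{sharp}
\mathscr C_k(X;q,a)\ll_\eta X^{1-\eta/5}/q\qquad(3\nmid k,\ 1\le k\le X^{\eta/5}).
\end{equation}

\begin{proof}[Proof of Corollary \ref{classes}]
Extend the indicator function of $I_j$ to an even function of period $2\pi$. It has mean $1/3$. The endpoints of $I_j$ are multiples of $\pi/3$, so the coefficient of $\cos k\theta$ vanishes for every positive $k$ divisible by $3$.

Let $L=X^{11\eta/60}$. Convolve with a fixed smooth even probability density, rescaled to have support in $[-1/L,1/L]$. The resulting function $\phi$ has the same two properties, and its $k$th coefficient is $O_A(k^{-1}(1+k/L)^{-A})$ for every $A$. The frequencies $k>X^{\eta/5}$ are negligible. By \eqref{sharp}, the sum of $\phi(\theta_p)$ over our primes is $P/3+O(X^{1-\eta/5+\eps}/q)$.

The function $\phi$ differs from the indicator only within $1/L$ of a multiple of $\pi/3$. If $\theta_p$ lies there and $p=\Nm(\varpi)$ with $\varpi$ primary, then \eqref{gaussfacts} gives $\operatorname{Im}\varpi\ll X^{1/2}/L$. So $\varpi$ lies in a rectangle of area $O(X/L)$ whose sides are both $\gg q$. This rectangle contains $O(X/(Lq^2))$ elements of each class in $\OO/q\OO$. By Lemma \ref{conic}, only $O(q^{1+\eps})$ classes have norm $a$. There are therefore $O(X^{1+\eps}/(Lq))$ such primes, which is acceptable.
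\end{proof}

\subsection{The average over moduli}
The frequencies divisible by $3$ correspond to Hecke characters. For these the classical proof of the Bombieri--Vinogradov theorem applies. We include it to cover the range that we need.

\begin{lemma}\label{hecke}
Let $A,B>0$ and $1\le|\ell|\le K\le(\log X)^B$, and let $W$ satisfy \eqref{Wcond}. Then
\[
\sum_{q\le X^{1/5}}\max_{(a,q)=1}\Big|\sum_{\substack{c\text{ primary}\\\Nm(c)\equiv a\md q}}\Lambda(c)\Big(\frac c{|c|}\Big)^\ell W\Big(\frac{\Nm(c)}X\Big)\Big|\ll_{A,B}\frac X{(\log X)^A}.
\]
\end{lemma}

\begin{proof}
For a Dirichlet character $\psi$, let $S(\psi)$ be the inner sum with the congruence condition replaced by the factor $\psi(\Nm(c))$. By orthogonality and passage to primitive characters, the left side is
\[
\ll X^{1/4}+\log X\sum_{r\le X^{1/5}}\frac1{\varphi(r)}\sum_{\substack{\psi\md r\\\psi\text{ primitive}}}|S(\psi)|.
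\]
Let $B'$ be large in terms of $A$ and $B$. The map $c\mapsto(c/|c|)^\ell\psi(\Nm(c))$ on primary generators is a Hecke character modulo $3r$ of infinite order. Its $L$-function has no pole and no exceptional zero. For $r\le(\log X)^{B'}$, the prime number theorem for Hecke characters \cite[Theorems 5.13 and 5.35]{IK} shows that $S(\psi)$ saves every power of $\log X$.

For larger $r$ use \eqref{vaughan} with $D=X^{1/10}$. The first two sums give smooth sums over a variable of norm $\gg X^{4/5}$. Split this variable into classes modulo $3r$, a modulus of norm $O(X^{2/5})$, and apply Poisson summation. The zero frequency vanishes because $\ell\ne0$, and the other frequencies are negligible.

In the third sum separate the variables as before, and group each of them by its norm. This gives bilinear forms over $\mathbb Z$ whose coefficients are bounded by $\log X$ times a fixed power of the divisor function. By the multiplicative large sieve \cite[Theorem 7.13]{IK}, the range $R<r\le2R$ contributes
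\[
\ll K(\log X)^{O(1)}\big(X/R+XD^{-1/2}+RX^{1/2}\big).
\]
Summing over dyadic $R$ between $(\log X)^{B'}$ and $X^{1/5}$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{bv}]
Let
\[
E(X;q):=\max_{(a,q)=1}\Big|\sum_{\substack{X<p\le2X\\p\equiv1\md3,\ p\equiv a\md q}}\big(\mathbf 1_I(\theta_p)-\delta\big)\Big|.
\]
Put $L=(\log X)^{A+1}$. The Erd\H os--Tur\'an inequality for the points $\pm\theta_p$ gives
\[
E(X;q)\ll\frac X{Lq}+\sum_{1\le k\le L}\frac1k\max_{(a,q)=1}|\mathscr C_k(X;q,a)|.
\]
For $3\nmid k$ we use \eqref{sharp}. For $3\mid k$ we use \eqref{unsmooth} with $K=(\log X)^{A+2}$, then \eqref{cosine} and Lemma \ref{hecke}. Inert primes and higher prime powers contribute $O(X^{1/2+\eps})$ for each $q$. Hence, for all $\eta,A>0$,
\begin{equation}\label{Ebound}
\sum_{q\le X^{1/5-\eta}}E(X;q)\ll_{\eta,A}\frac X{(\log X)^A}.
\end{equation}

Now choose $\eta$ with $\sigma<(1-\eta)(1/5-\eta)$. Bound the primes below $2X^{1-\eta}$ trivially, and cover the remaining primes up to $X$ by dyadic ranges, to which \eqref{Ebound} applies. The theorem then follows from the Bombieri--Vinogradov theorem for the moduli $3q$.
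\end{proof}

\subsection{Bounded gaps}

\begin{proof}[Proof of Theorem \ref{gaps}]
We first recall what we need from \cite{May}. Let $\{h_1,\dots,h_k\}$ be an admissible set. Let $P_0$ be the product of the primes up to $\log\log\log X$, and choose $v_0$ so that every $v_0+h_i$ is coprime to $P_0$. Let $R=X^\rho$, with $0<\rho<1/10$ fixed. Maynard constructs weights
\[
w_n=\Big(\sum_{d_i\mid n+h_i\ (1\le i\le k)}\lambda_{d_1,\dots,d_k}\Big)^2
\qquad(X\le n<2X,\ n\equiv v_0\md{P_0}).
\]
The $\lambda_{d_1,\dots,d_k}$ are real and $O((\log X)^k)$. They vanish unless $d_1\cdots d_k$ is squarefree, coprime to $P_0$ and at most $R$. Put
\[
S_1=\sum_nw_n,\qquad S_2=\sum_nw_n\,\#\{i:n+h_i\text{ is prime}\}.
\]
By \cite[Propositions 4.1--4.3]{May}, for large $k$ the weights can be chosen so that
\begin{equation}\label{maynard}
S_1\gg\frac X{\log X},\qquad S_2\ge\rho\,(\log k-2\log\log k-2)\,S_1
\end{equation}
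for all large $X$.

Put $t=10m/\delta$ and $k=\lceil C_1t^2e^t\rceil$, where $C_1$ is a large absolute constant. Then $\log k-2\log\log k-2>t$. Taking $\rho$ close enough to $1/10$, we deduce from \eqref{maynard} that
\begin{equation}\label{positive}
\delta S_2-mS_1\gg X/\log X.
\end{equation}
Let the $h_i$ be three times the first $k$ primes exceeding $k$. This set is admissible and has diameter $O(k\log k)$. We may take $v_0\equiv1\md3$, so that every $n+h_i$ is congruent to $1$ modulo $3$.

Let $S_2(I)$ be defined like $S_2$, but counting only those $i$ with $n+h_i\in\mathcal P_I$. Expand the square in $S_2(I)-\delta S_2$. Each nonempty term restricts $n+h_i$ to one reduced class modulo $3q$, where $3\nmid q$ and $q\le P_0R^2$. For each $i$, a given $q$ arises at most $\tau_{3k}(q)$ times, where $\tau_{3k}$ is the $3k$-fold divisor function. Therefore
\[
S_2(I)-\delta S_2\ll(\log X)^{2k}\sum_{q\le P_0R^2}\tau_{3k}(q)\big(E(X;q)+1\big).
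\]
We have $E(X;q)\ll X/q$ and $2\rho<1/5$. So the Cauchy--Schwarz inequality and \eqref{Ebound} bound the right side by $O(X/(\log X)^2)$.

With \eqref{positive} this gives $S_2(I)>mS_1$ for all large $X$. Hence for some $n\in[X,2X)$ at least $m+1$ of the numbers $n+h_i$ lie in $\mathcal P_I$. Since $k\log k\ll t^3e^t$, the theorem follows.
\end{proof}

\section{The Type-I estimate}\label{typeIsec}

We keep the notation of \S\ref{thetasec}.

\subsection{Two lemmas on cusps}
The first lemma gives the cancellation among constant terms.

\begin{lemma}\label{cancel}
Let $t\ne1$ be primary, squarefree and coprime to $q$, and let $y\in q^{-1}\OO$. Then
\[
\sum_{\substack{s\md t\\(s,t)=1}}C\Big(\frac{3s}t+y\Big)=0.
\]
\end{lemma}

\begin{proof}
By \eqref{cusptransform}, $C$ is periodic modulo $3\OO$. We may therefore write the points as $r/t+y$, where $r$ runs over a reduced system of residues modulo $t$ consisting of multiples of $9q^2$. For each $r$ choose a multiple $r^*$ of $9q^2$ with $rr^*\equiv1\md t$, and put
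\[
\gamma_r=\begin{pmatrix}r&(rr^*-1)/t\\t&r^*\end{pmatrix}\in\operatorname{SL}_2(\OO),\qquad
T_y=\begin{pmatrix}1&y\\0&1\end{pmatrix}.
\]
The matrices $\gamma_r$ are all congruent modulo $9q^2$. Fix one residue $r_0$, and let $r\ne r_0$. Then $\gamma=T_y\gamma_r\gamma_{r_0}^{-1}T_{-y}$ lies in $\Gamma_1(3)$ and maps $r_0/t+y$ to $r/t+y$. The entries of its first column are
\[
\alpha=1+r\kappa+yt\kappa\qquad\text{and}\qquad t\kappa,\qquad\text{where }\kappa=r_0^*-r^*\ne0.
\]

Since $9q^2\mid\kappa$, the element $\alpha$ is congruent to $1$ modulo $9$ and modulo every prime factor of $\kappa$. Reciprocity and its supplements give $(\frac\kappa\alpha)_3=1$. Also $\alpha\equiv rr_0^*\md t$. Hence
\[
\chi(\gamma)=\cub t\alpha=\cub\alpha t=\cub{rr_0^*}t.
\]
By \eqref{cusptransform}, $C(r/t+y)$ is a constant multiple of $(\frac rt)_3$. This character is nontrivial, so the sum vanishes.
\end{proof}

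The second lemma shows that a typical rational point is not close to another cusp of small denominator. For $v>0$ and $x\in\mathbb Q(\omega)$ put
\[
h^*(x):=\max\Big\{1,\ \max_{x'\ne x,\infty}h_{x'}(x,v)\Big\}.
\]
This function is periodic modulo $\OO$.

\begin{lemma}\label{average}
For $0\ne Q\in\OO$ we have, uniformly in $v$,
\[
\sum_{x\in Q^{-1}\OO/\OO}h^*(x)^{4/3}\ll\Nm(Q).
\]
\end{lemma}

\begin{proof}
Suppose that $h^*(x)>T\ge1$. By \eqref{height} there are $s,t\in\OO$ with
\[
0<\Nm(t)<\frac1{vT},\qquad0<|tx-s|^2<\frac vT.
\]
Fix $t$ and let $u=(t,Q)$. Then $tx-s$ is a nonzero point of the lattice $uQ^{-1}\OO$, so it takes $O(v\Nm(Q)/(T\Nm(u)))$ values. Each value arises from at most $\Nm(u)$ classes $x$. There are $O(1/(vT))$ choices of $t$. Thus $h^*(x)>T$ for $O(\Nm(Q)T^{-2})$ classes $x$, and we sum over dyadic $T$.
\end{proof}

\subsection{Sums of theta coefficients}

\begin{lemma}\label{thetasum}
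Let $Y\ge1/4$ and $(b,q)=1$. Let $d$ be primary, squarefree and coprime to $q$. Then
\[
\sum_{\substack{m\text{ primary},\ d\mid m\\\Nm(m)\equiv b\md q}}\tau(m)V\Big(\frac m{\sqrt Y}\Big)
\ll K^3q^\eps\Big(Y^{1/2}q^{1/2}+\frac{Y^{5/6}}{q^{1/2}\Nm(d)}\Big).
\]
\end{lemma}

\begin{proof}
The indicator function of the primary $m$ with $\Nm(m)\equiv b\md q$ is periodic modulo $3q$. Write it as
\[
\sum_{y\in q^{-1}\OO/3\OO}F(y)\,\check e(\lambda^{-3}my).
\]
Parseval's identity and Lemma \ref{conic} give
\begin{equation}\label{parseval}
\sum_y|F(y)|^2\ll q^{-1+\eps}.
\end{equation}
We detect the condition $d\mid m$ by averaging $\check e(\lambda^{-3}m\cdot3s/d)$ over $s\md d$.

The Bessel function $K_{1/3}$ is smooth and positive on $(0,\infty)$. So Fourier inversion gives
\[
V(z)=K_{1/3}(4\pi|\lambda^{-3}z|)\int_{\mathbb C}\Phi(\xi)\,\check e(\lambda^{-3}z\xi)\,d\xi
\]
for a Schwartz function $\Phi$. By Plancherel's theorem, $(1+|\xi|/K)^3\Phi(\xi)$ has bounded $L^2$-norm. The Cauchy--Schwarz inequality then gives
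\begin{equation}\label{Phibound}
\int_{\mathbb C}|\Phi(\xi)|(1+|\xi|)^{4/3}\,d\xi\ll K^3.
\end{equation}

Put $v=Y^{-1/2}\le2$. By (T2), the sum in the lemma equals
\begin{equation}\label{thetaintegral}
\frac{Y^{1/2}}{\Nm(d)}\int_{\mathbb C}\Phi(\xi)\sum_yF(y)\sum_{s\md d}\vartheta\Big(\frac{3s}d+y+v\xi,\,v\Big)\,d\xi.
\end{equation}
The term $C_0v^{2/3}$ drops out because $m=0$ is not primary. The points $x=3s/d+y$ run once over $(dq)^{-1}\OO/3\OO$.

We claim that, for $w=(x+v\xi,v)$,
\begin{equation}\label{thetaapprox}
\vartheta(w)=C(x)h_x(w)^{2/3}+O\big((1+|\xi|)^{4/3}h^*(x)^{2/3}\big).
\end{equation}
Let $x'$ be a cusp for which $h_{x'}(w)$ is maximal. If $x'=x$, the claim is (T3). Otherwise both $\vartheta(w)$ and $C(x)h_x(w)^{2/3}$ are $O(h_{x'}(w)^{2/3})$. By \eqref{height}, and since $h_\infty(w)\le2$, we have $h_{x'}(w)\ll(1+|\xi|)^2h^*(x)$. This proves the claim.

Insert \eqref{thetaapprox} into \eqref{thetaintegral}. For the error term use the Cauchy--Schwarz inequality in $(y,s)$, followed by \eqref{parseval}, \eqref{Phibound} and Lemma \ref{average} with $Q=dq$. It contributes
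\[
\ll\frac{K^3Y^{1/2}}{\Nm(d)}\big(\Nm(d)q^{-1+\eps}\big)^{1/2}\big(\Nm(d)q^2\big)^{1/2}\ll K^3Y^{1/2}q^{1/2+\eps}.
\]

For the main term, group the fractions $s/d$ by their reduced denominator $t\mid d$. Let $t_y$ be the denominator of $y$. Then $x$ has denominator $tt_y$, and
\[
h_x(w)=\frac{Y^{1/2}}{\Nm(tt_y)(1+|\xi|^2)}
\]
does not depend on the numerator. By Lemma \ref{cancel}, only $t=1$ contributes. Each divisor $t'$ of $q$ in $\OO$ is the denominator of $O(\Nm(t'))$ classes $y$, so $\sum_y\Nm(t_y)^{-4/3}\ll q^\eps$. By \eqref{parseval} and \eqref{Phibound}, the main term contributes
\[
\ll\frac{K^3Y^{5/6}}{\Nm(d)}\sum_y\frac{|F(y)|}{\Nm(t_y)^{2/3}}\ll\frac{K^3Y^{5/6}q^{-1/2+\eps}}{\Nm(d)}.\qedhere
\]
\end{proof}

\subsection{Removal of the cubes}

\begin{proof}[Proof of Proposition \ref{typeI}]
The sum vanishes unless $d$ is squarefree, coprime to $q$ and of norm at most $4X$. By (T2) and M\"obius inversion,
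\[
\overline{\g(c)}=\sum_{f^3m=c}\mu(f)\,|f|\,\tau(m)
\]
for primary $c$. Insert this into the complex conjugate of our sum. Only those $f$ with $(f,q)=1$ and $\Nm(f)^3\le4X$ occur. For each of them, $m$ is a multiple of $d/(d,f)$ whose norm lies in a fixed reduced class modulo $q$. Apply Lemma \ref{thetasum} with $Y=X/\Nm(f)^3$ and a rotation of $\overline V$. The total is
\[
\ll K^3q^\eps\sum_{\Nm(f)^3\le4X}\Big(\frac{X^{1/2}q^{1/2}}{\Nm(f)}+\frac{X^{5/6}\,\Nm((d,f))}{q^{1/2}\Nm(d)\Nm(f)^2}\Big).
\]
Since $\Nm((d,f))\le\Nm(f)$, the sum over $f$ costs a factor $O(\log X)$.
\end{proof}

\section{The Type-II estimate via two Poisson summations}\label{typeIIsec}

Fix $q$. For $H>0$ and $N\ge1$, let $\Delta(H,N)$ be the least nonnegative number such that
\[
\sum_{\substack{h\in\OO\\0<\Nm(h)\le H}}\Big|\sum_n\beta_n\cub hn\Big|^2\le\Delta(H,N)\|\boldsymbol\beta\|_2^2
\]
for all $N$-admissible $\boldsymbol\beta$. No congruence condition is placed on $h$, and $\Delta(H,N)=0$ if $H<1$. Conjugating $\boldsymbol\beta$ shows that the same inequality holds with the symbol conjugated.

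\subsection{Poisson summation}
We shall use the next lemma once with $r=1$ and once with $r=q$.

\begin{lemma}\label{poisson}
Let $r\in\{1,q\}$, $(b,r)=1$ and $M,N\ge1$. For every $N$-admissible $\boldsymbol\beta$,
\begin{multline*}
\sum_{\substack{\Nm(m)\le M\\\Nm(m)\equiv b\md r}}\Big|\sum_n\beta_n\cub mn\Big|^2\\
\ll(MNq)^\eps\bigg(\frac Mr+\sup\frac{j^{1/2}M_1}{r^{3/2}N_1}\,\Delta\Big(\frac{r^2N_1^2}{j^2M_1},N_2\Big)\bigg)\|\boldsymbol\beta\|_2^2.
\end{multline*}
The supremum is over positive integers $j\mid r$ and real numbers with $M/N\le M_1\le M$ and $1\le N_2\le N_1\le N$.
\end{lemma}

\begin{proof}
Fix a radial Schwartz function $\phi\ge0$ on $\mathbb C$, with $\phi\ge1$ on the unit disc, such that
\[
\Omega(|u|^2):=\frac2{\sqrt3}\int_{\mathbb C}\phi(z)\,\check e\Big(\frac{-uz}\lambda\Big)\,dz
\]
vanishes for $|u|\ge1$. We majorise the condition $\Nm(m)\le M$ by $\phi(m/\sqrt M)$ and expand the square.

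Write the two inner variables as $cn_1$ and $cn_2$, with $(n_1,n_2)=1$. The product of the symbols is
\[
\psi(m)\sum_{d\mid c,\ d\mid m}\mu(d),\qquad\text{where}\quad\psi(m)=\cub m{n_1}\overline{\cub m{n_2}}.
\]
Fix $c$ and $d\mid c$, and put $M_1=M/\Nm(d)$ and $N_1=N/\Nm(c)$. The elements $c,n_1,n_2$ are coprime to $r$. We replace $m$ by $dm$, so that $\Nm(m)\equiv b_1\md r$ for some reduced class $b_1$. Poisson summation modulo $rn_1n_2$ transforms the sum over $m$ into
\begin{equation}\label{dual}
\frac{\psi(d)M_1}{r^2\Nm(n_1n_2)}\sum_{h\in\OO}\Omega\Big(\frac{\Nm(h)M_1}{r^2\Nm(n_1n_2)}\Big)
\sum_{\substack{x\md{rn_1n_2}\\\Nm(x)\equiv b_1\md r}}\psi(x)\,\check e\Big(\frac{hx}{\lambda rn_1n_2}\Big).
\end{equation}

In the complete sum write $x=x_0n_1n_2+x_1rn_2+x_2rn_1$. The sum over $x_0\md r$ is $\mathcal K(h,b_2;r)$, where
\[
b_2\,\Nm(n_1n_2)\equiv b_1\md r.
\]
Since $\boldsymbol\beta$ is admissible, $\Nm(n_1)$ and $\Nm(n_2)$ are determined modulo $r$ by $c$. Hence \emph{$b_2$ does not depend on $n_1$ or $n_2$}. The sums over $x_1$ and $x_2$ are Gauss sums of primitive characters, and $(\frac{n_2}{n_1})_3\overline{(\frac{n_1}{n_2})_3}=1$ by reciprocity. Put $u(n)=(\frac{\lambda rd}n)_3\,\g(n)$. Then \eqref{dual} equals
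\begin{equation}\label{dual2}
\frac{M_1}{r^2}\sum_{h\in\OO}\mathcal K(h,b_2;r)\,\frac{u(n_1)\overline{u(n_2)}}{|n_1n_2|}\,
\overline{\cub h{n_1}}\cub h{n_2}\,\Omega\Big(\frac{\Nm(h)M_1}{r^2\Nm(n_1n_2)}\Big).
\end{equation}

The term $h=0$ vanishes unless $n_1=n_2=1$. By Lemma \ref{conic}, its total contribution is $O((Nq)^\eps Mr^{-1}\|\boldsymbol\beta\|_2^2)$.

The other terms vanish unless $\Nm(h)\le H:=r^2N_1^2/M_1$, and we impose this restriction. The Mellin transform $\widetilde\Omega(s)$ decays rapidly on the line $\operatorname{Re}s=\eps$. We apply Mellin inversion on that line, and remove the condition $(n_1,n_2)=1$ by M\"obius inversion. Multiplying \eqref{dual2} by $\beta_{cn_1}\overline{\beta_{cn_2}}$ and summing over $n_1,n_2$, we find that the terms with $h\ne0$ give
\[
\frac{M_1}{r^2}\cdot\frac1{2\pi i}\int_{(\eps)}\widetilde\Omega(s)\sum_f\mu(f)\sum_{0<\Nm(h)\le H}
\mathcal K(h,b_2;r)\Big(\frac{r^2}{\Nm(h)M_1}\Big)^sA_f(h,s)\overline{A_f(h,\bar s)}\,ds.
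\]
Here $f$ runs over primary elements, and
\[
A_f(h,s):=\sum_n\beta_{cfn}\,u(fn)\,\Nm(fn)^{s-1/2}\,\overline{\cub h{fn}}.
\]

In $A_f$ we have $\Nm(fn)\asymp N_1$, and the sequence $n\mapsto\beta_{cfn}$ is $N_2$-admissible with $N_2=N/\Nm(cf)$. Apply Lemma \ref{conic}, write $h=jh'$, and absorb the symbol $(\frac jn)_3$ into the coefficients. By the Cauchy--Schwarz inequality in $h'$, the last integral expression is
\[
\ll(MNq)^\eps\sum_f\sum_{j\mid r}\frac{j^{1/2}M_1}{r^{3/2}N_1}\,\Delta\Big(\frac H{j^2},N_2\Big)\sum_n|\beta_{cfn}|^2.
\]
Finally we sum over $c$ and $d\mid c$. Each element of the support of $\boldsymbol\beta$ is counted $O(N^\eps)$ times, and the lemma follows.
\end{proof}

\subsection{A first bound for $\Delta$}
Theorem \ref{hbsieve} alone leads to the term $H^{1/3}N$ in a bound for $\Delta(H,N)$. We now use the sparse support of $\boldsymbol\beta$ to reduce that term.

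\begin{lemma}\label{first}
For $H>0$ and $N\ge1$,
\[
\Delta(H,N)\ll(HN)^\eps\big(H+q^{1/3}(HN)^{2/3}+q^{-1/6}H^{1/3}N\big).
\]
\end{lemma}

\begin{proof}
We may assume that $H\ge1$, and we normalise so that $\|\boldsymbol\beta\|_2=1$. We suppress factors $(HN)^\eps$.

Write $h=\zeta\lambda^ih_1h_2^2h_3^3$, where $\zeta$ is a unit, $h_1,h_2,h_3$ are primary, and $h_1h_2$ is squarefree. Fix $\zeta$ and $i$, and restrict to dyadic ranges $H_\nu\le\Nm(h_\nu)<2H_\nu$ with $H_\nu\ge1$. Put
\[
A=\max(H_1,H_2),\qquad B=\min(H_1,H_2),\qquad C=H_3.
\]
Then $AB^2C^3\le H$. Let $\Sigma$ be the contribution of these ranges. We have three bounds:
\begin{align}
\Sigma&\ll BC\big(A+N+(AN)^{2/3}\big)\ll H+(HN)^{2/3}+(B/A)^{1/3}H^{1/3}N,\label{b1}\\
\Sigma&\ll C\big((AB)^2+N\big)\ll(A/B)^{2/3}H^{4/3}+(AB)^{-1/3}H^{1/3}N,\label{b2}\\
\Sigma&\ll ABC(1+N/q)\ll H+(AB)^{2/3}q^{-1}H^{1/3}N.\label{b3}
\end{align}
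For \eqref{b1}, apply Theorem \ref{hbsieve} to the longer of the sums over $h_1$ and $h_2$, absorbing the other symbols into $\boldsymbol\beta$. For \eqref{b2}, fix $h_3$. The characters $n\mapsto(\frac n{h_1})_3(\frac n{h_2})_3^2$ are distinct and primitive modulo $h_1h_2$, so reciprocity and Theorem \ref{huxley} apply. For \eqref{b3}, use the Cauchy--Schwarz inequality, noting that the support of $\boldsymbol\beta$ has $O(N^\eps(1+N/q))$ elements.

If $A\ge q^{1/2}B$, then \eqref{b1} is enough. It is also enough if $H\ge N$, since then $H^{1/3}N\le(HN)^{2/3}$. So assume that $A<q^{1/2}B$ and $H<N$. In this case
\[
(A/B)^{2/3}H^{4/3}\le q^{1/3}(HN)^{2/3}.
\]
We conclude by using \eqref{b2} if $AB\ge q^{1/2}$, and \eqref{b3} otherwise.
\end{proof}

\subsection{A second bound for $\Delta$}

\begin{lemma}\label{second}
For $H>0$ and $N\ge1$,
\[
\Delta(H,N)\ll(HNq)^\eps\big(H+q^{1/3}H^{1/3}N+q^{-1/6}(HN)^{2/3}\big).
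\]
\end{lemma}

\begin{proof}
We may assume that $H\ge1$. Apply Lemma \ref{poisson} with $r=1$ and $M=H$, and then Lemma \ref{first}. Since $N_2\le N_1$, we have
\[
\frac{M_1}{N_1}\Delta\Big(\frac{N_1^2}{M_1},N_2\Big)\ll(HN)^\eps\big(N_1+q^{1/3}M_1^{1/3}N_1+q^{-1/6}(M_1N_1)^{2/3}\big).
\]
The lemma follows because $M_1\le H$, $N_1\le N$ and $N\le q^{1/3}H^{1/3}N$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{sieve}]
Apply Lemma \ref{poisson} with $r=q$, and then Lemma \ref{second}. Every term in Lemma \ref{second} contains $H$ to a power at least $1/3$. So replacing $H$ by $H/j^2$ gains at least $j^{-2/3}$, which absorbs the factor $j^{1/2}$. Hence
\[
\frac{j^{1/2}M_1}{q^{3/2}N_1}\Delta\Big(\frac{q^2N_1^2}{j^2M_1},N_2\Big)
\ll(Mq)^\eps\Big(q^{1/2}N_1+\frac{(M_1N_1)^{2/3}}{q^{1/2}}+\frac{M_1^{1/3}N_1}{q^{1/3}}\Big).
\]
We have $M_1\le M$ and $N_1\le N$. Since $N\le M$, we also have $M^{1/3}N\le(MN)^{2/3}$. Adding the term $M/q$ from Lemma \ref{poisson} gives the theorem.
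\end{proof}

\end{document}
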